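# Finite groups with the same twisted group rings over every commutative ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct arbitrarily large families of pairwise non-isomorphic finite groups whose twisted group rings agree over every commutative ring. The groups have odd order divisible by only two primes, for example 3 and 13. This answers a problem of Margolis and Schnabel, who asked for two such groups for fields alone. The construction also gives, for any two distinct primes $p,q$, non-isomorphic groups of order $p^aq^b$ with isomorphic integral group rings. In particular, the integral isomorphism problem has a negative answer for groups of odd order.

## 1. Introduction

Let $R$ be a commutative ring and let $G,H$ be finite groups. Following Margolis and Schnabel [MS1], write $G\sim_R H$ if there is a group isomorphism $\Psi:H^2(G,R^\times)\to H^2(H,R^\times)$ such that $R^\alpha G\cong R^{\Psi(\alpha)}H$ for every class $\alpha$. The *twisted group ring isomorphism problem* asks for the $\sim_R$-classes, and in particular when $G\sim_R H$ forces $G\cong H$.

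### Previous results

* By [MS1, Theorem 1.3], two groups of order $p^2q^2$ are $\sim_{\mathbb C}$-equivalent if their complex group algebras and their Schur multipliers are isomorphic. The same holds for groups of order $p^4$ that are not of central type. This gives non-isomorphic $\sim_{\mathbb C}$-equivalent groups, for instance four of order $3^2\cdot 19^2$.
* Over $\mathbb C$, this work was extended to further families of $p$-groups [KKS], to all groups of order $p^5$ with $p\ge5$ [HKS], and to families of order $p^6$ [HS].
* The widest range of coefficients was reached in [MS3, Theorem 2]. For each odd prime $p$ there are non-isomorphic groups of order $p^4$ that are equivalent over every field of characteristic different from $p$. They are inequivalent in characteristic $p$.
* Dade's groups [Da] have isomorphic group algebras over all fields, but they are not $\sim_{\mathbb Q}$-equivalent [MS3, Theorem 3]. Margolis and Schnabel ask whether non-isomorphic groups can be equivalent over all fields ([MS2, Problem 1.2], [MS3, Problem 1.3]).
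* For untwisted rings, Hertweck [He] found non-isomorphic groups of order $2^{21}\cdot97^{28}$ with isomorphic integral group rings. The case of odd order is recorded as open in the introduction of [MS1].

To my knowledge, both the problem for all fields and the problem for odd order have remained open.

### New results

Call a pair of odd primes $(p,q)$ *admissible* if $q\mid p-1$ and neither $-1$ nor $-2$ is a power of $q$ modulo $p$. The pair $(13,3)$ is admissible. Every odd prime $q$ occurs in infinitely many admissible pairs (Lemma 9).

**Theorem A.** *Let $(p,q)$ be admissible and let $n\ge1$. There are pairwise non-isomorphic groups $G_0,\dots,G_n$ of the same order $p^aq^b$ such that $G_i\sim_R G_j$ for all $i,j$ and every commutative ring $R$. The isomorphisms of twisted group rings are $R$-algebra isomorphisms.*

**Theorem B.** *For any two distinct primes $p,q$ there are non-isomorphic groups $X,Y$ of the same order $p^aq^b$ with $\mathbb ZX\cong\mathbb ZY$.*

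Thus the failure of $\sim_{\mathbb C}$ to determine groups with two prime divisors, shown in [MS1], persists when all commutative rings are used at once.

The number of primes is optimal. Indeed, $G\sim_{\mathbb Z}H$ implies $\mathbb ZG\cong\mathbb ZH$, and $p$-groups are determined by their integral group rings [RS]. So are metabelian groups [Wh], so Theorem A cannot hold at order $p^2q^2$ itself. Our exponents $a,b$ are large, and we do not try to minimise them.

### Method and credit

The groups $X$ and $Y$ differ by a central twist in one relation. We write down one isomorphism of their group rings over $\mathbb Z[1/q]$ and another over the localisation $\mathbb Z_{(q)}$. The two differ by conjugation with a product of unipotent elements, and this allows us to glue them over $\mathbb Z$.

Replacing a generator by its product with a unit of the group ring of a normal subgroup is an idea of Mazur [Ma] and Hertweck [He]. Their unit induces an outer automorphism of that subgroup; ours centralise it and are only locally integral. Working prime by prime follows Roggenkamp and Zimmermann [RZ]. The gluing is an elementary case of strong approximation. Encoding a graph in a group of class two, in order to control automorphisms, goes back to Heineken and Liebeck [HL].

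Besides textbook representation theory and group homology, we use one external result, a special case of the classification of graphical regular representations completed by Godsil [Go].

**GRR theorem.** *Every non-abelian group of odd order greater than $32$ is the vertex set of a simple undirected graph whose automorphisms are exactly the left translations.*

For a finite group $U$ we write $\widehat U=|U|^{-1}\sum_{x\in U}x$.

## 2. The groups

In Sections 2–4, $p$ is an odd prime and $q\neq p$ is a prime with $q\not\equiv1\pmod p$. We fix a subgroup $T\le\mathbb F_p^\times$ of odd order $r\in\{1,q\}$. Theorem B uses $r=1$ and Theorem A uses $r=q$.

### 2.1. The group $P$

For $n\geq 1$, let $F_n=\mathbb Z/p^n\times\mathbb Z/p^n\times\mathbb Z/p^{n+1}$ with the product
$$(i,j,l)(i',j',l')=(i+i',\ j+j',\ l+l'+pij').$$
Put $k=(0,0,1)$, and define the homomorphism $\lambda:F_n\to\mathbb F_p$ by $\lambda(i,j,l)=l \bmod p$. The element $k$ is central in $F_n$, and $k^p$ is the commutator of $(1,0,0)$ and $(0,1,0)$. Since $(i,j,l)^m=(mi,mj,ml+p\binom m2 ij)$ and $p$ is odd,
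$$g^{p^n}=(k^{p^n})^{\lambda(g)}\qquad(g\in F_n).\tag{1}$$
Set $F=F_3$ and $c=k^{p^3}\in F$. Reducing the coordinates gives a surjection $F\to F_1$ compatible with $\lambda$.

Let $M$ be the space of all functions $F_1\to\mathbb F_p$. The group $F$ acts on $M$ through $F_1$ by $(gm)(s)=m(sg)$. Let $B\le M$ consist of the functions that are constant on the fibres of $\lambda$. We name three elements of $B$:

* $z$ is the constant function $1$;
* $y$ is the function $\lambda$;
* $b$ is the indicator function of $\ker\lambda$.

Let $D=\mathbb F_p\times M\times M$ with the product
$$(t,m,n)(t',m',n')=(t+t',\ m+m',\ n+n'+tm').$$
This group has exponent $p$. We identify $M$ with the central subgroup $\{(0,0,n)\}=[D,D]$. The group $T\times F$ acts on $D$ by
$$(\tau,g)\cdot(t,m,n)=(\tau t,\ \tau^{-1}gm,\ gn).$$
Define
$$P=D\rtimes(T\times F).$$
Extend $\lambda$ to $P$ by making it zero on $DT$, and let $L$ be its kernel in $P$. From now on $k$ denotes the element of $F\le P$. As a subgroup of $P$, we write $M$ multiplicatively.

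**Lemma 1.**

(a) *The elements $z,c$ are central in $P$ and have order $p$. The subgroup $B$ is normal in $P$ and central in $L$. Moreover $kyk^{-1}=yz$ and $\prod_{i=0}^{p-1}k^ibk^{-i}=z$.*

(b) *The elements $z$ and $k^p$ lie in $[L,L]$.*

(c) *If $x\in P\setminus L$, then $c\in\langle x\rangle$.*

(d) *If $x\in P\setminus L$ normalises a subgroup $U$ of index $p$ in $M$, then $B\le U$.*

*Proof.* (a) The element $c$ is central in $F$ and has trivial image in $F_1$. The group $P$ acts on $M$ through $F_1$, and on $B$ by shifting the value of $\lambda$. In particular, $k^ibk^{-i}$ is the indicator function of $\lambda^{-1}(-i)$. All the claims follow.

(b) We have $z\in[D,D]$, and $k^p$ is a commutator of two elements of $F\cap L$.

(c) Let $g$ be the $F$-component of $x$. Then $x^{rp^2}\in Dg^{rp^2}$. The element $g^{rp^2}$ centralises $D$, because $F_1$ has exponent $p^2$. Since $D$ has exponent $p$, equation (1) gives $x^{rp^3}=g^{rp^3}=c^{r\lambda(x)}$. This element generates $\langle c\rangle$.

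(d) By (1), the image $x_1$ of $x$ in $F_1$ has order $p^2$. Hence $x$ acts trivially on $M/U$, that is, $(x_1-1)M\le U$ in additive notation. The space $(x_1-1)M$ consists of the functions whose sum over every coset $s\langle x_1\rangle$ is zero. On such a coset $\lambda$ takes each value exactly $p$ times. So $B\le(x_1-1)M$. ∎

Put
$$E=\langle y,z\rangle,\qquad A=E\times\langle c\rangle,\qquad \bar P=P/A.$$
Both $E$ and $A$ are elementary abelian, normal in $P$ and central in $L$. The group $\bar P$ is non-abelian of odd order greater than $32$. Fix a graph $\Gamma$ on $\bar P$ as in the GRR theorem.

### 2.2. The group $Q$

Let $\mathbb F=\mathbb F_q(\omega)$, where $\omega$ is a primitive $p$-th root of unity. Neither $\omega$ nor $\omega^2$ lies in $\mathbb F_q$. Let $\chi:A\to\mathbb F^\times$ be the character with $\chi(E)=1$ and $\chi(c)=\omega$. It is $P$-invariant.

The induced $\mathbb FP$-module
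$$V=\operatorname{Ind}_A^P\chi=\bigoplus_{s\in\bar P}V_s$$
is a sum of lines, which $P$ permutes by left translation. Put
$$W=\bigoplus_{(s,t)}V_s\otimes_{\mathbb F}V_t,$$
where $(s,t)$ runs over the ordered pairs of adjacent vertices of $\Gamma$. For $\xi,\xi'\in V$, let $\beta(\xi,\xi')\in W$ be the coordinate projection of $\xi\otimes\xi'$. The map $\beta$ is bilinear and $P$-equivariant.

Let $Q=V\times W$ with the product
$$(\xi,\eta)(\xi',\eta')=(\xi+\xi',\ \eta+\eta'+\beta(\xi,\xi')).$$
This is a $q$-group on which $P$ acts by automorphisms. The subgroup $W$ is central, and $Q/W\cong V$. The group $E$ acts trivially on $Q$, and $c$ acts by $(\xi,\eta)\mapsto(\omega\xi,\omega^2\eta)$.

**Lemma 2.** *There is a homomorphism $\pi:\operatorname{Aut}(Q)\to\bar P$ that is trivial on inner automorphisms and sends the automorphism induced by $x\in P$ to $xA$.*

*Proof.* The graph $\Gamma$ is regular of some valency $\delta\ge1$. Distinct vertices have distinct open neighbourhoods and distinct closed neighbourhoods, since otherwise a transposition would be an automorphism of $\Gamma$.

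Choose a basis vector in each $V_s$. Let $0\ne\xi\in V$ have support $\Sigma\subseteq\bar P$. Let $\partial\Sigma$ be the set of vertices outside $\Sigma$ with a neighbour in $\Sigma$. Let $m$ be the number of components of the subgraph induced on $\Sigma$.

The elements $(\xi,\eta)$ and $(\xi',\eta')$ commute if and only if $\xi_s\xi'_t=\xi'_s\xi_t$ for all adjacent $s,t$. This says that $\xi'$ vanishes on $\partial\Sigma$ and is proportional to $\xi$ on each component of $\Sigma$. So the conjugacy class of $(\xi,\eta)$ has size $|\mathbb F|^{\ell}$, where
$$\ell=|\Sigma\cup\partial\Sigma|-m.$$
There are three cases.

* If $|\Sigma|=1$, then $\ell=\delta$.
* If $|\Sigma|\ge2$ and $\Sigma$ contains no edge, then $\partial\Sigma$ contains two distinct open neighbourhoods. So $\ell=|\partial\Sigma|\ge\delta+1$.
* If $\Sigma$ contains an edge, the closed neighbourhoods of its two ends cover at least $\delta+2$ vertices of $\Sigma\cup\partial\Sigma$. They miss the other $m-1$ components of $\Sigma$. So again $\ell\ge\delta+1$.

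Hence $Z(Q)=W$, and the non-central elements of smallest class size are those lying over the nonzero vectors of the lines $V_s$.

An automorphism of $Q$ therefore induces an additive automorphism of $V$ preserving $\bigcup_sV_s$. An additive subgroup contained in this union lies in a single line, so the lines are permuted. Distinct vertices $s,t$ are adjacent exactly when the preimages of $V_s$ and $V_t$ in $Q$ do not commute. The permutation thus lies in $\operatorname{Aut}(\Gamma)=\bar P$. This defines $\pi$, and it has the stated properties. ∎

**Lemma 3.** *If $e\neq\widehat Q$ is a primitive central idempotent of $\mathbb QQ$, then its stabiliser in $P$ is contained in $L$.*

*Proof.* By Lemma 1(c), it suffices to show that $c$ does not fix $e$.

Consider the space of functions $Q\to\mathbb Q$ whose value at $g$ depends only on the conjugacy class of $\langle g\rangle$. It has two bases permuted by $c$. One is indexed by the conjugacy classes of cyclic subgroups. The other consists of the characters of the simple $\mathbb QQ$-modules [Se, §13.1]. Comparing traces, we see that $c$ fixes as many primitive central idempotents as conjugacy classes of cyclic subgroups.

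Suppose that $c$ fixes the class of $\langle g\rangle$, where $g=(\xi,\eta)\ne1$. Then $(\omega\xi,\omega^2\eta)$ is conjugate to a power of $g$. If $\xi\neq0$, this gives $\omega\in\mathbb F_q$. If $\xi=0$, then $g$ is central and we get $\omega^2\in\mathbb F_q$. Both are impossible. So $c$ fixes exactly one primitive central idempotent, namely $\widehat Q$. ∎

### 2.3. The groups $X$ and $Y$

Define
$$X=Q\rtimes P,\qquad N=QL,\qquad S=QD.$$
Regard $\lambda$ as a homomorphism $X\to\mathbb F_p$ with kernel $N$. Note that $z\in Z(X)$ and $E\le Z(N)$.

For $x,x'\in X$, put $\gamma(x,x')=1$ if the representatives of $\lambda(x)$ and $\lambda(x')$ in $\{0,\dots,p-1\}$ have sum at least $p$. Otherwise put $\gamma(x,x')=0$. This is the usual carry cocycle. Let $Y$ be the set $X$ with the group law
$$x*x'=z^{\gamma(x,x')}xx'.$$

The two products agree whenever one factor lies in $N$. Thus $N$ is a normal subgroup of index $p$ in both groups, and each element acts on $N$ in the same way in both. In other words, $Y$ is the cyclic extension of $N$ by an element $k$ that acts as it does in $X$, but satisfies
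$$k^{*p}=zk^p.\tag{2}$$
Here $k^{*p}$ is the $p$-th power in $Y$. Since $z\in S$, the two groups have a common quotient
$$\Delta=X/S=Y/S\cong T\times F.$$

## 3. The groups are not isomorphic

**Proposition 4.** $X\not\cong Y$.

*Proof.* First, $Q$ is the largest normal $q$-subgroup of both groups. This is clear if $r=1$. If $r=q$, then $T$ is a Sylow $q$-subgroup of both $X/Q$ and $Y/Q$. It has prime order, and it is not normal because it does not centralise the normal $p$-subgroup $D$.

Suppose that $\sigma:Y\to X$ is an isomorphism. Then $\sigma(Q)=Q$. For $x$ in the common underlying set, let $\bar x$ be its image in $X/QA=\bar P$. In either group, conjugation by $x$ on $Q$ has image $\bar x$ under $\pi$. Hence
$$\overline{\sigma(x)}=s\bar xs^{-1},\qquad s=\pi(\sigma|_Q).$$
After composing $\sigma$ with an inner automorphism of $X$, we may assume that $s=1$.

Let $\rho:Y\to P$ be $\sigma$ followed by the projection $X\to P$. Then $\rho(x)\in Ax$ for all $x\in P$. Since $A\le Z(L)$, the map $l\mapsto\rho(l)l^{-1}$ is a homomorphism $L\to A$. It is trivial on $[L,L]$. By Lemma 1(b) and (2),
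$$\rho(k)^p=\rho(zk^p)=zk^p.$$

On the other hand, $\rho(k)=hk$ for some $h\in A$, so
$$\rho(k)^p=\Big(\prod_{i=0}^{p-1}k^ihk^{-i}\Big)k^p.$$
The product in brackets is multiplicative in $h\in A$. It equals $1$ for $h=z$ and for $h=c$. For $h=y$ it equals $y^pz^{p(p-1)/2}$, which is $1$ because $p$ is odd. Thus $\rho(k)^p=k^p$, a contradiction. ∎

## 4. The integral group rings are isomorphic

The group rings of $X$ and $Y$ are graded by $\Delta$. The homogeneous components are the spans of the cosets of $S$.

**Proposition 5.** *There is a $\Delta$-graded ring isomorphism $\mathbb ZY\to\mathbb ZX$.*

*Proof.* Let $\kappa$ be the automorphism $x\mapsto kxk^{-1}$ of $\mathbb QN$. Subscripts of idempotents are read modulo $p$.

**Step 1: idempotents.** Suppose that $P$ permutes a finite set of pairwise orthogonal idempotents of $\mathbb QN$, with all stabilisers contained in $L$. Then each $P$-orbit splits into $p$ orbits under $L$, which $k$ permutes cyclically. Choose one $L$-orbit in each $P$-orbit, and add up the members of the chosen orbits. The result is an $L$-invariant idempotent. Its $p$ translates under $\kappa$ are orthogonal and add up to the sum of the whole set.

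Put $\varepsilon=\widehat Q$. We apply this observation to three sets:

* the primitive central idempotents of $\mathbb QQ$ other than $\varepsilon$, using Lemma 3;
* the primitive idempotents $\widehat{\langle yz^i\rangle}-\widehat E$ of $\mathbb QE$ for $0\le i<p$, using Lemma 1(a);
* the primitive idempotents $\widehat U-\widehat M$ of $\mathbb QM$ with $|M:U|=p$ and $B\not\le U$, using Lemma 1(d).

We obtain decompositions
$$1-\varepsilon=\sum_{i=0}^{p-1}e_i,\qquad 1-\widehat{\langle z\rangle}=\sum_{i=0}^{p-1}f_i,\qquad 1-\widehat B=\sum_{i=0}^{p-1}h_i .$$
In each sum the terms are orthogonal $L$-invariant idempotents, and $\kappa$ raises the subscript by one. Moreover
$$e_i\in\mathbb Z[1/q]Q,\qquad f_i\in\mathbb Z[1/p]E,\qquad h_i\in\mathbb QM.$$

The elements $\varepsilon,e_i,f_i$ are central in $\mathbb QN$. If $x$ is central in $\mathbb QL$, then $\varepsilon x$ is central in $\mathbb QN$. This applies to $\varepsilon b$, $\varepsilon h_i$ and $\varepsilon\widehat B$. All these elements lie in the $\kappa$-stable commutative algebra
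$$\mathcal C=\varepsilon\,\mathbb QM\oplus e_0\mathbb QM\oplus\dots\oplus e_{p-1}\mathbb QM\ \subseteq\ \mathbb QS.$$

**Step 2: two local isomorphisms.** Define
$$u=\varepsilon b+(1-\varepsilon)+(z-1)e_0\ \in\ \mathbb Z[1/q]S,$$
$$v=1+(z-1)f_0\ \in\ \mathbb Z_{(q)}S.$$
Both are central in $\mathbb QN$, and $u^p=v^p=1$. By Lemma 1(a) and Step 1,
$$\prod_{i=0}^{p-1}\kappa^i(u)=\varepsilon z+(1-\varepsilon)z=z,\qquad
\prod_{i=0}^{p-1}\kappa^i(v)=1+(z-1)\big(1-\widehat{\langle z\rangle}\big)=z.\tag{3}$$

So the units $uk$ and $vk$ of $\mathbb QX$ act on $N$ as $k$ does, and both have $p$-th power $zk^p$. By (2), there are algebra homomorphisms $\varphi,\psi:\mathbb QY\to\mathbb QX$ that are the identity on $N$ and satisfy
$$\varphi(k)=uk,\qquad\psi(k)=vk.$$
The element $(uk)^i$ is a unit of $\mathbb Z[1/q]S$ times $k^i$. Likewise $(vk)^i$ is a unit of $\mathbb Z_{(q)}S$ times $k^i$. Hence $\varphi$ and $\psi$ are $\Delta$-graded isomorphisms, and
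$$\varphi(\mathbb Z[1/q]Y)=\mathbb Z[1/q]X,\qquad\psi(\mathbb Z_{(q)}Y)=\mathbb Z_{(q)}X.\tag{4}$$

**Step 3: the two isomorphisms are conjugate.** Put $w=uv^{-1}$. Define $w_0=1$ and $w_{i+1}=w\,\kappa(w_i)$. Then $w_i^p=1$ for all $i$, and $w_p=1$ by (3).

Put $d_i=\varepsilon h_i+e_i$. The elements $\varepsilon\widehat B,d_0,\dots,d_{p-1}$ are orthogonal central idempotents of $\mathbb QN$ with sum $1$. The automorphism $\kappa$ fixes $\varepsilon\widehat B$ and sends $d_i$ to $d_{i+1}$. Since $b,z\in B$, we have $w\,\varepsilon\widehat B=\varepsilon\widehat B$.

Define
$$a=\varepsilon\widehat B+\sum_{i=0}^{p-1}d_iw_i\ \in\ \mathcal C.$$
This element is central in $\mathbb QN$, and $a^p=1$. Furthermore
$$w\,\kappa(a)=\varepsilon\widehat B+\sum_{i=0}^{p-1}d_{i+1}w_{i+1}=a.$$
Hence $a(vk)a^{-1}=a\,\kappa(a)^{-1}vk=wvk=uk$. As $a$ commutes with $N$, we conclude that
$$\varphi(x)=a\,\psi(x)\,a^{-1}\qquad(x\in\mathbb QY).\tag{5}$$

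**Step 4: $a$ is a product of unipotent elements.** We claim that
$$a=(1+\nu_1)\cdots(1+\nu_m)\quad\text{with }\nu_j\in\mathbb QS\text{ and }\nu_j^2=0.\tag{6}$$

Let $e$ run over $\varepsilon,e_0,\dots,e_{p-1}$, and write $a=\sum_e e\,a_e$ with $a_e\in\mathbb QM$. Multiplication by $e$ is injective on $\mathbb QM$, because $0\neq e\in\mathbb QQ$ and $Q\cap M=1$. Therefore $a_e^p=1$.

The idempotents $e$ commute with $D$, and $a=\prod_e(1-e+ea_e)$. If $a_e=\prod_j(1+\mu_j)$ with $\mu_j\in\mathbb QD$ and $\mu_j^2=0$, then $1-e+ea_e=\prod_j(1+e\mu_j)$. So it suffices to factor each $a_e$ in this way inside $\mathbb QD$.

The primitive idempotents of $\mathbb QM$ are $\widehat M$ and the elements $\iota=\widehat U-\widehat M$ with $|M:U|=p$. They are central in $\mathbb QD$. Since $\mathbb Q$ has no non-trivial $p$-th root of unity, $\widehat Ma_e=\widehat M$. Thus
$$a_e=\prod_\iota(1-\iota+\iota a_e).$$

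Fix $\iota=\widehat U-\widehat M$, let $K=\iota\,\mathbb QM\cong\mathbb Q(\zeta_p)$, and choose $n\in M\setminus U$. The elements $\iota\cdot(1,0,0)$ and $\iota\cdot(0,n,0)$ of $\mathbb QD$ both have $p$-th power $\iota$. They commute up to the factor $\iota\cdot(0,0,n)$, which is a primitive $p$-th root of unity in $K$. These are the standard defining relations of the algebra of $p\times p$ matrices over $K$. So the two elements generate over $K$ a copy of that algebra, with identity $\iota$.

In this copy, $\iota a_e$ is a scalar matrix. Its determinant is $(\iota a_e)^p=\iota$, so it lies in $\mathrm{SL}_p(K)$. Hence it is a product of elementary matrices $\iota+\mu$, each with $\mu^2=0$. Then $1-\iota+\iota a_e$ is the product of the corresponding elements $1+\mu$. This proves (6).

**Step 5: gluing.** Put
$$a(t)=(1+t\nu_1)\cdots(1+t\nu_m),\qquad\text{so that}\qquad a(t)^{-1}=(1-t\nu_m)\cdots(1-t\nu_1).$$
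Choose a positive integer $n_0$ prime to $q$ with $n_0\nu_j\in\mathbb Z[1/q]S$ for all $j$.

The expressions $a(t)^{-1}a$ and $a^{-1}a(t)$ are polynomials in $t$ with coefficients in $\mathbb QS$. Both equal $1$ at $t=1$. So there is an exponent $n_1$ such that both lie in $\mathbb Z_{(q)}S$ for every integer $t\equiv1\pmod{q^{n_1}}$.

Choose such a $t$ divisible by $n_0$, and put $g=a(t)$. Then
$$g\in(\mathbb Z[1/q]S)^\times,\qquad g^{-1}a\in(\mathbb Z_{(q)}S)^\times.$$
Define $\theta:\mathbb QY\to\mathbb QX$ by
$$\theta(x)=g^{-1}\varphi(x)\,g=(g^{-1}a)\,\psi(x)\,(g^{-1}a)^{-1}.$$
The two expressions agree by (5).

By (4), the first expression shows that $\theta(\mathbb Z[1/q]Y)=\mathbb Z[1/q]X$. The second shows that $\theta(\mathbb Z_{(q)}Y)=\mathbb Z_{(q)}X$. Since $\mathbb Z[1/q]\cap\mathbb Z_{(q)}=\mathbb Z$, we obtain $\theta(\mathbb ZY)=\mathbb ZX$. Finally, $\theta$ is $\Delta$-graded because $\varphi$ is graded and $g\in\mathbb QS$. ∎

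**Proof of Theorem B.** Name the primes so that $q<p$. Then $p$ is odd and $q\not\equiv1\pmod p$. Take $T=1$ and apply Propositions 4 and 5. ∎

## 5. Twisted group rings

We write $H_i(G)$ for integral homology. Call a surjection of finite groups a *2-equivalence* if it induces isomorphisms on $H_1$ and $H_2$.

**Lemma 6.** *Let $G\to\Lambda$ and $G'\to\Lambda$ be 2-equivalences. Suppose that there is a $\Lambda$-graded ring isomorphism $\mathbb ZG\to\mathbb ZG'$. Then $G\sim_RG'$ for every commutative ring $R$, via $R$-algebra isomorphisms.*

*Proof.* The universal coefficient sequence
$$0\to\operatorname{Ext}(H_1(G),R^\times)\to H^2(G,R^\times)\to\operatorname{Hom}(H_2(G),R^\times)\to0$$
is natural in $G$. So the inflation maps from $H^2(\Lambda,R^\times)$ to $H^2(G,R^\times)$ and to $H^2(G',R^\times)$ are isomorphisms. Put $\Psi=\inf_{G'}\circ\inf_G^{-1}$.

Let $\alpha\in Z^2(\Lambda,R^\times)$. The algebra $R^{\inf\alpha}G$ is the $R$-module $RG$ with the product $x\circ x'=\alpha(s,s')\,xx'$, for $x,x'$ homogeneous of degrees $s,s'\in\Lambda$. The same description holds for $G'$. The given graded isomorphism, tensored with $R$, respects these products. ∎

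**Lemma 7.** *Let $J$ be a normal subgroup of a finite group $G$. Suppose that a central element $g$ of $G/J$ has no nonzero fixed point on $H_1(J)$ or on $H_2(J)$. Then $G\to G/J$ is a 2-equivalence.*

*Proof.* For $j=1,2$, the map $g-1$ is an automorphism of the finite $G/J$-module $H_j(J)$. It induces zero on $H_i(G/J,H_j(J))$, because a central element acts trivially on homology [Br, III.8]. So these groups vanish for all $i$. The Lyndon–Hochschild–Serre spectral sequence now gives the claim. ∎

**Proposition 8.** *Let $(p,q)$ be admissible and let $|T|=q$. Then $X\to\Delta$ and $Y\to\Delta$ are 2-equivalences.*

*Proof.* We use two standard facts. First, $H_2(C)\cong\bigwedge^2C$ naturally for an abelian group $C$ [Br, V.6]. Second, for a central subgroup $Z$ of a group $J$ there is Ganea's natural exact sequence [Ga]
$$H_1(J)\otimes Z\to H_2(J)\to H_2(J/Z)\to Z\to H_1(J)\to H_1(J/Z)\to0.\tag{7}$$
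Let $G$ be $X$ or $Y$. We apply Lemma 7 to each of the maps $G\to G/Q\to\Delta$.

*The first map.* The element $c$ is central in $G/Q$. Apply (7) with $J=Q$ and $Z=W$. It shows that $H_1(Q)$ and $H_2(Q)$ have $c$-invariant filtrations whose factors are subquotients of
$$V,\qquad W,\qquad \textstyle\bigwedge^2V,\qquad V\otimes W,\qquad W\otimes W.$$
Here all spaces and products are taken over $\mathbb F_q$. The eigenvalues of $c$ on these five spaces are powers of $\omega$, with exponents of the respective forms
$$q^i,\qquad 2q^i,\qquad q^i+q^j,\qquad q^i+2q^j,\qquad 2q^i+2q^j.$$
None of these is divisible by $p$, because neither $-1$ nor $-2$ is a power of $q$ modulo $p$. Hence $c-1$ is bijective on $H_1(Q)$ and $H_2(Q)$, and Lemma 7 applies.

*The second map.* Its kernel is $D$. A generator $\tau$ of $T$ is central in $\Delta$, and $\tau^2\ne1$ because $q$ is odd. It acts trivially on $M=[D,D]$. On the two summands of $H_1(D)=D/M=\mathbb F_p\oplus M$ it acts by the scalars $\tau$ and $\tau^{-1}$. So it does not have the eigenvalue $1$ on $H_1(D)$ or on $H_1(D)\otimes M$.

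Next,
$$H_2(D/M)=(\mathbb F_p\otimes M)\oplus\textstyle\bigwedge^2M,$$
and $\tau$ acts on these summands by $1$ and $\tau^{-2}$. In (7), with $J=D$ and $Z=M$, the map $H_2(D/M)\to M$ is surjective because $M=[D,D]$. It is $T$-equivariant, so it kills the second summand. The first summand has order $|M|$, so the kernel is exactly the second summand.

By (7), $\tau$ has no nonzero fixed point on $H_2(D)$, and Lemma 7 applies again. ∎

**Proof of Theorem A.** An admissible pair has $q<p$, so Sections 2–4 apply with $|T|=q$. Put
$$G_i=X^i\times Y^{n-i}\qquad(0\le i\le n).$$
By Proposition 4 and the Krull–Remak–Schmidt theorem, some directly indecomposable group occurs with different multiplicities in $X$ and $Y$. Hence the $G_i$ are pairwise non-isomorphic.

Taking tensor products of the isomorphism of Proposition 5 with identity maps shows that the rings $\mathbb ZG_i$ are isomorphic as $\Delta^n$-graded rings. By Proposition 8 and the Künneth formula, each map $G_i\to\Delta^n$ is a 2-equivalence. Lemma 6 completes the proof. ∎

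Finally, we justify the claims made about admissible pairs.

**Lemma 9.** *The pair $(13,3)$ is admissible. For each odd prime $q$ there are infinitely many primes $p$ such that $(p,q)$ is admissible.*

*Proof.* The powers of $3$ modulo $13$ are $1,3,9$, which gives the first claim.

The field $K=\mathbb Q(\zeta_{4q},q^{1/4})$ is Galois over $\mathbb Q$. It has degree at most $2$ over $\mathbb Q(\zeta_{4q})$, since the latter contains $\sqrt q$. If $\zeta_8\in K$, then $K=\mathbb Q(\zeta_{8q})$ would be abelian over $\mathbb Q$. This is impossible, because $K$ contains the non-normal field $\mathbb Q(q^{1/4})$.

By Chebotarev's theorem, infinitely many primes $p$ split completely in $K$ but not in $K(\zeta_8)$. Such a prime satisfies $p\equiv1\pmod q$ and $p\equiv5\pmod8$, and $q$ is a fourth power modulo $p$. Since $p\equiv5\pmod8$, the residue $-1$ is not a fourth power and $-2$ is not a square. So $(p,q)$ is admissible. ∎
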